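# Convex regularizers from optimal transport: optimal sampling rates for arbitrary unions of models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a universal constant, the best convex regularizer for an arbitrary signal prior, as measured by the Gaussian distance that governs compressed sensing and denoising. It is the Brenier potential between the prior and the Gaussian measure. The same argument shows that a union of $N$ models costs only a constant factor and $O(\log N)$ extra measurements.

Every union of $N$ subspaces of dimension $k$, however coherent, admits a norm that recovers each of its points from $O(k+\log N)$ Gaussian measurements, with the sharp coefficient $2$ in front of $\log N$. We obtain norms that reach the nonconvex sampling rate for simultaneously sparse and low-rank matrices and, up to a logarithm of the ambient dimension, for low-rank tensors. Finally, a single restricted isometry condition turns these guarantees into deterministic uniform ones. The regularizers are not claimed to be efficiently computable.

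## 1. Introduction

A signal $x$ in a model $\Sigma\subset\mathbb R^n$ is observed through $y$ with $|y-Mx|\le\eta$. It is estimated by
$$\hat x\in\operatorname{argmin}\{f(x'):\ |Mx'-y|\le\eta\}.\tag{P}$$
Traonmilin and Gribonval [1] gave a restricted isometry (RIP) condition under which a *given* $f$ succeeds. They ended with the design problem: does a given model admit a good convex regularizer, and which one is best?

Throughout, $|\cdot|$ is the Euclidean norm, $g$ is a standard Gaussian vector with law $\gamma$, and $C,c>0$ are universal constants. A *Gaussian* $M$ is an $m\times n$ matrix with independent $N(0,1/m)$ entries. For a closed convex set $A$ and a convex function $f$, put
$$\rho(A)^2=\mathbb E\operatorname{dist}(g,A)^2,\qquad D(f,x)=\rho(\partial f(x))^2,\qquad D(\Sigma)=\inf_f\sup_{x\in\Sigma}D(f,x).$$
Here $\rho(\emptyset)=\infty$, and the infimum is over convex $f:\mathbb R^n\to\mathbb R$. Taking $f=0$ shows $D(\Sigma)\le n$.

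The quantity $D(f,x)$ is a standard measure of a regularizer [3, 4, 5]. About $D(f,x)$ Gaussian measurements recover $x$ exactly, and a constant multiple of that number recovers it stably. It also bounds the risk of denoising with $f$. Lemma 7 recalls these facts.

### 1.1 Previous results

**Optimal regularizers.** Traonmilin, Gribonval and Vaiter [2] proved that the $\ell^1$ and nuclear norms optimize certain RIP-based criteria. For two further models they optimized weights within a small family. Leong et al. [18] characterize regularizers that are optimal for a likelihood criterion, rather than for sampling rate.

**Unions of subspaces.** Exhaustive search stably recovers any union of $N$ subspaces of dimension $k$ from $O(k+\log N)$ measurements [6]. The convex guarantees we know depend on coherence or conditioning [7], already for $k=1$ [1, §6]. For dictionaries, they need a well-conditioned dictionary [8], compressible analysis coefficients [9], or signal-dependent geometric parameters [10]. The rate $O(\log N)$ is known for the vertices of a vertex-transitive polytope [3].

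**Simultaneous structures.** For $d\times d$ matrices of rank $r$ with $s$ nonzero rows and columns, combinations of the $\ell^1$ and nuclear norms need $\Omega(\min(s^2,rd))$ measurements [11, 12]. Oymak et al. [11] concluded that an entirely new convex relaxation is needed. Richard, Obozinski and Vert [13] obtained $O(s\log d)$ with an NP-hard norm, for rank one and factors whose nonzero entries have comparable size.

**Tensors.** For order $p$, side $d$ and Tucker rank $r$, nonconvex recovery needs $O(r^p+pdr)$ measurements. The sum of nuclear norms needs $\Omega(rd^{p-1})$, and a square unfolding achieves $O(r^{\lfloor p/2\rfloor}d^{\lceil p/2\rceil})$ [14]. For $p=3$, the tensor nuclear norm gives rates of order $r^2d$ [15].

### 1.2 New results

**Theorem 1 (arbitrary subspaces).** Let $V_1,\dots,V_N\subset\mathbb R^n$ be linear subspaces of dimension at most $k$, and let $\varepsilon>0$. There is a norm $f$ with
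$$D(f,x)\le k+\big(\sqrt k+\sqrt{2\log N}\big)^2+\varepsilon\qquad\text{for all }x\in\textstyle\bigcup_jV_j.$$
For any weights $\pi_j>0$ with sum $1$, there is also a norm with
$$D(f,x)\le 3\dim V_j+4\log(1/\pi_j)+\varepsilon\qquad\text{for all }j\text{ and }x\in V_j.$$
For affine subspaces, both bounds hold with a finite convex function $f$.

For example, take *any* dictionary with $d$ atoms. One norm recovers each $k$-sparse signal from $(2+o(1))k\log(d/k)$ Gaussian measurements as $d/k\to\infty$. This is the rate of $\ell^1$ minimization in an orthonormal basis.

By Lemma 7(b), the weighted bound gives a convex penalized least squares estimator, computed from $x_0+\sigma g$, with
$$\mathbb E|\hat x-x_0|^2\le\min_j\Big\{\operatorname{dist}(x_0,V_j)^2+\sigma^2\big(3\dim V_j+4\log\tfrac1{\pi_j}+\varepsilon\big)\Big\}.$$
This is a model selection oracle inequality [17] with leading constant one. In particular, for every regression design, some convex penalty attains the prediction rate of best subset selection. Coordinate-separable convex penalties cannot do this [16].

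For a Borel probability measure $\mu$ on $\mathbb R^n$, the Brenier–McCann theorem [19] gives a convex $\psi:\mathbb R^n\to\mathbb R$, unique up to a constant, with $\nabla\psi(g)\sim\mu$. Let $F_\mu=\psi^*$ be its convex conjugate.

**Theorem 2 (optimal transport gives the best regularizer).**

(a) For every $\mu$ and every convex $f:\mathbb R^n\to\mathbb R$,
$$\int D(\sqrt2F_\mu,x)\,d\mu\le12\int D(f,x)\,d\mu .$$

(b) For every nonempty $\Sigma$, with $\mu$ ranging over the finitely supported probability measures on $\Sigma$,
$$D(\Sigma)\le\sup_\mu\int D(\sqrt2F_\mu,x)\,d\mu\le12\,D(\Sigma).$$

(c) For arbitrary sets $\Sigma_1,\dots,\Sigma_N$,
$$D(\Sigma_1\cup\dots\cup\Sigma_N)\le12\max_jD(\Sigma_j)+16\log N.$$

These bounds concern each signal separately. The next theorem gives uniform recovery, which is the setting of [1]. Call $\Sigma$ *homogeneous* if $\mathbb R\Sigma=\Sigma$. A matrix $M$ has RIP constant $\delta$ on a set if $\big||Mz|^2-|z|^2\big|\le\delta|z|^2$ on that set.

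**Theorem 3 (one RIP for every model).** Let $\Sigma$ be homogeneous, and let $f$ be a norm with $D(f,x)\le D$ on $\Sigma$. Let $\tilde f$ be the atomic norm whose unit ball is $\overline{\operatorname{conv}}\{u\in\Sigma:f(u)\le1\}$. Suppose $M$ has RIP constant $1/2$ on the set of sums of $\lfloor36D\rfloor+1$ elements of $\Sigma$. Then (P) with $\tilde f$ gives $|\hat x-x|\le6\eta$ for all $x\in\Sigma$.

**Corollary 4.** Every union $\Sigma$ of $N$ subspaces of dimension at most $k$, with $k\ge1$, has an atomic norm for which the following holds. For Gaussian $M$, with probability at least $1-Ce^{-cm}$, simultaneously for all $x\in\Sigma$:

(a) if $m\ge C(k+\log N)^2$, then $|\hat x-x|\le6\eta$;

(b) if $m\ge C(k+\log N)$, then $|\hat x-x|\le4\eta+Ce^{-cm/k}|x|$.

**Corollary 5.** For $d,p\ge2$, each of the following models has a norm $f$ satisfying the stated bound at every point of the model.

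| Model | Bound on $D(f,x)$ |
|---|---|
| $d\times d$ matrices of rank $\le r$ with $\le s$ nonzero rows and columns | $C\,(rs+s\log(ed/s))$ |
| tensors in $(\mathbb R^d)^{\otimes p}$ with Tucker ranks $\le r$ | $C\,(r^p+pdr)\,p\log d$ |
| tensors in $(\mathbb R^d)^{\otimes p}$ with tensor-train ranks $\le r$ | $C\,p^2dr^2\log d$ |

The last result shows that the constant $2$ is sharp, that $D(\Sigma)$ is the right quantity, and that Theorem 3 needs more than the secant set $\Sigma-\Sigma$ used in [1].

**Proposition 6.**

(a) Let $\Sigma$ be the $k$-sparse vectors, so $N=\binom nk$. For every finite convex $f$, some $x\in\Sigma$ needs $(2-o(1))\log N$ Gaussian measurements to be recovered with probability $1/2$, as $n/k\to\infty$.

(b) Let $f$ be a norm with $|\cdot|\le f\le\kappa|\cdot|$ that recovers each $x\in\Sigma$ from $m\ge1$ Gaussian measurements with probability at least $1/2$. Then $D(\Sigma)\le Cm+16\log(3+\log_2\kappa)$.

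(c) For each $N\ge3$ there is a union $\Sigma$ of $N$ lines with this property. For every convex $f$ that is finite on $\Sigma$, exact recovery fails for some $M$ with RIP constant $5/N$ on $\Sigma-\Sigma$.

Conversely to (b), Lemma 8 gives every homogeneous $\Sigma$ a norm with $\kappa\le4\sqrt n$ and $D(f,x)\le(\sqrt{D(\Sigma)}+3)^2$. So $D(\Sigma)+1$ is, up to constants and the $\log\log\kappa$ term, the least number of Gaussian measurements that any norm needs.

**Method.** The bound in [3] for vertex-transitive polytopes uses the fact that all normal cones have equal Gaussian measure. Optimal transport enforces such a balance without any symmetry. A minimax argument then passes from priors to the worst case.

## 2. Tools

Write $\Pi_A$ for the projection onto $A$, and $\|Z\|=(\mathbb E|Z|^2)^{1/2}$ for a random vector $Z$. We use four standard facts.

**(F1) Entropy.** Let $H(\nu)$ be the relative entropy of $\nu$ with respect to the standard Gaussian. If $\nu(A)=1$, then $H(\nu)\ge\log(1/\gamma(A))$, with equality for $\nu=\gamma(\cdot\mid A)$. Talagrand's inequality [20] couples $Z\sim\nu$ with $g$ so that $\|Z-g\|^2\le2H(\nu)$. The coupling can be chosen measurably in $\nu$.

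**(F2) Concentration.** A $1$-Lipschitz function of $g$ has variance at most $1$. It exceeds its mean by $t$ with probability at most $e^{-t^2/2}$.

**(F3) Properties of $\rho$.** Jensen's inequality gives $\operatorname{dist}(0,A)\le\rho(A)$. The map $f\mapsto\rho(\partial f(x))$ is convex, because $\partial f_1(x)+\partial f_2(x)\subset\partial(f_1+f_2)(x)$. If all limit points of all sequences $v_i\in A_i$ lie in $A$, then $\rho(A)\le\liminf\rho(A_i)$ by Fatou's lemma.

**(F4) Descent cones.** Let $T$ be the closed cone generated by $\{z:f(x+z)\le f(x)\}$. Since $\langle v,z\rangle\le0$ for $v\in\partial f(x)$ and $z\in T$, we have $|\Pi_Tg|\le\operatorname{dist}(g,\partial f(x))$. The statistical dimension is $\mathrm{sd}=\|\Pi_Tg\|^2$. For a norm and $x\ne0$, it equals $\rho(\operatorname{cone}\partial f(x))^2$. If $m\le\mathrm{sd}$, exact recovery has probability at most $4\exp(-(\mathrm{sd}-m)^2/(16\,\mathrm{sd}))$; see [4] and [14, Corollary 4].

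The next lemma is essentially known.

**Lemma 7.** Let $f$ be finite and convex, with $D(f,x)\le R^2$.

(a) For Gaussian $M$, with probability at least $1-2e^{-t^2/4}$,
$$\sqrt m\,|Mz|+f(x+z)-f(x)\ge(\sqrt{m-1}-R-t)\,|z|\qquad\text{for all }z.\tag{1}$$

(b) For any $x_0$, the minimizer $\hat x$ of $\frac12|x_0+\sigma g-\cdot|^2+\sigma f$ satisfies $\mathbb E|\hat x-x_0|^2\le|x-x_0|^2+\sigma^2R^2$.

If the bracket in (1) is positive, noiseless recovery is exact. If it is at least $\sqrt m/2$, then (P) gives $|\hat x-x|\le4\eta$.

*Proof.* (a) Let $h$ be the support function of $\partial f(x)$, so that $f(x+z)-f(x)\ge h(z)$. Let $g'$ be an independent standard Gaussian vector in $\mathbb R^m$. Gordon's min–max theorem [21] gives
$$\mathbb P\Big(\min_{|z|=1}\big[\sqrt m|Mz|+h(z)\big]<a\Big)\le2\,\mathbb P\Big(\min_{|z|=1}\big[|g'|-\langle g,z\rangle+h(z)\big]\le a\Big).$$
The last minimum is at least $|g'|-\operatorname{dist}(g,\partial f(x))$. This is a $\sqrt2$-Lipschitz function with mean at least $\sqrt{m-1}-R$. Apply (F2) and homogeneity in $z$.

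(b) Let $v$ be the projection of $g$ onto $\partial f(x)$. Monotonicity of $\partial f$ gives $\langle\hat x-x_0,\hat x-x\rangle\le\sigma\langle g-v,\hat x-x\rangle$. Hence
$$|\hat x-x_0|^2+|\hat x-x|^2-|x-x_0|^2\le\sigma^2|g-v|^2+|\hat x-x|^2.$$
Take expectations. ∎

Put $\tau(s)=\|(|g|-s)_+\|$. Then $\tau(\sqrt n)\le1$, and $\tau(s)\to0$ as $s\to\infty$.

**Lemma 8 (from priors to the worst case).** Let $b:\Sigma\to[0,b_{\max}]$. Suppose that for every finitely supported probability measure $\mu$ on $\Sigma$, some proper convex $F:\mathbb R^n\to\mathbb R\cup\{\infty\}$ satisfies $\int D(F,x)\,d\mu\le\int b\,d\mu$.

Then for every $s>0$ there is a convex $(\sqrt{b_{\max}}+s)$-Lipschitz function $f$ with
$$\rho(\partial f(x))\le\sqrt{b(x)}+\tau(s)\qquad\text{for all }x\in\Sigma.$$
If $\Sigma$ and $b$ are invariant under nonzero scalings, $f$ can be taken to be a seminorm.

Adding $\varepsilon|\cdot|$ turns a seminorm into a norm and increases $\rho(\partial f(x))$ by at most $\varepsilon$.

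*Proof.* Fix a finite set $S\subset\Sigma$ and $\alpha\in(0,1)$.

*Minimax.* Let $\mathcal R$ be the set of $\beta\in\mathbb R^S$ for which some proper convex $F$ has $D(F,x)\le\beta_x$ on $S$. It is nonempty, and convex by (F3). Suppose it contains no $\beta$ with $\beta<b+\alpha$ on $S$. Separation then gives a probability vector $\mu$ with $\int\beta\,d\mu\ge\int b\,d\mu+\alpha$ for all $\beta\in\mathcal R$.

Apply the hypothesis to $\mu'=(1-t)\mu+t\,\mathrm{Unif}(S)$, which has full support. This gives $\beta\in\mathcal R$ with $(1-t)\int\beta\,d\mu\le\int b\,d\mu'$, a contradiction for small $t$. So some $F$ has $D(F,x)\le b(x)+\alpha$ on $S$.

*Truncation.* Put $L=\sqrt{b_{\max}+\alpha}+s$ and
$$f(u)=\max\{F(x)+\langle v,u-x\rangle:\ x\in S,\ v\in\partial F(x),\ |v|\le L\}.$$
This function is convex and $L$-Lipschitz. For $x\in S$, the set $\partial f(x)$ contains every $v\in A:=\partial F(x)$ with $|v|\le L$. Let $g_s$ be the projection of $g$ onto the ball of radius $s$. Then
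$$|\Pi_Ag_s|\le|\Pi_A0|+s\le L,\qquad |g-\Pi_Ag_s|\le|g-\Pi_Ag|+|g-g_s|.$$
Hence $\rho(\partial f(x))\le\sqrt{b(x)+\alpha}+\tau(s)$ on $S$.

*Compactness.* Consider the convex $L$-Lipschitz functions that vanish at $0$ and satisfy this last bound. By Arzelà–Ascoli and (F3), they form a nonempty convex set that is compact for locally uniform convergence. These sets decrease as $S$ grows and $\alpha$ decreases. Their intersection $\mathcal F$ is therefore nonempty, which proves the first claim.

*Symmetry.* In the invariant case, the commuting continuous linear maps $f\mapsto f(t\,\cdot)/|t|$, for $t\ne0$, preserve $\mathcal F$. By the Markov–Kakutani theorem they have a common fixed point. It is a seminorm. ∎

**Transport cells.** Let $\mu$ have finite support $S$. Put $X=\nabla\psi(g)$ and $A_x=\partial F_\mu(x)$. Up to a null set, the closed convex set $A_x$ equals $\{\nabla\psi=x\}$, so $\gamma(A_x)=\mu(x)$. Almost surely $g\in A_X$, and $X$ is the unique maximizer of $\langle g,x\rangle-F_\mu(x)$ over $x\in S$.

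## 3. Proof of Theorem 1

Fix $\theta>0$, and put $k_j=\dim V_j$ and
$$b_j=(2+1/\theta)k_j+2(1+\theta)\log(1/\pi_j).$$
For $x\in\bigcup V_j$, let $j(x)$ minimize $b_j$ among the indices with $x\in V_j$, and put $b(x)=b_{j(x)}$. We verify the hypothesis of Lemma 8 with $F=F_\mu$.

Let $J=j(X)$, and condition on an event $\{J=j\}$ of probability $p_j>0$. Write $g=U+W$, where $U$ is the component parallel to $V_j$ and $W$ is orthogonal to it. Let $H_1$ be the relative entropy of the law of $U$. Let $H_2(u)$ be that of $W$ given $U=u$. The chain rule gives
$$H_1+\mathbb EH_2(U)=\log(1/p_j).$$

On this event, $X$ maximizes $\langle g,x\rangle-F_\mu(x)$ over $\{x\in S:j(x)=j\}$. Differences of such points are parallel to $V_j$. Therefore **$X$ is determined by $U$**.

Given $U=u$, the vector $u+W$ thus lies in one fixed cell $A_x$. Couple $W$ with a standard Gaussian $W'$ as in (F1). Let $U'$ be an independent standard Gaussian parallel to $V_j$. Since $U'+W'\sim\gamma$,
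$$\rho(A_x)^2\le\|U'-u\|^2+\|W'-W\|^2\le k_j+|u|^2+2H_2(u).$$
Applying (F1) to $U$ gives
$$\mathbb E|U|^2\le(\sqrt{k_j}+\sqrt{2H_1})^2\le(1+1/\theta)k_j+2(1+\theta)H_1.$$
Together,
$$\mathbb E[D(F_\mu,X)\mid J=j]\le(2+1/\theta)k_j+2(1+\theta)\log(1/p_j).$$
Average over $j$ and use $\sum p_j\log(1/p_j)\le\sum p_j\log(1/\pi_j)$. This yields $\int D(F_\mu,x)\,d\mu\le\int b\,d\mu$.

Now apply Lemma 8 with $s$ large. The choice $\theta=1$ gives the weighted bound. For $\pi_j=1/N$, the first bound follows from
$$\inf_{\theta>0}\big[(2+1/\theta)k+2(1+\theta)\log N\big]=k+(\sqrt k+\sqrt{2\log N})^2.\qquad∎$$

## 4. Proof of Theorem 2

The main step is an inequality for two convex sets. If $A$ is far from a typical Gaussian vector and $B$ is close to one, then $(A+B)/\sqrt2$ has much larger measure than $A$.

**Lemma 9.** Let $A$ be closed and convex with $\gamma(A)>0$. Let $B$ be nonempty, compact and convex. Then
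$$\rho(\sqrt2A)^2\le12\,\rho(B)^2+16\,\Lambda,\qquad\text{where }\Lambda=\log\frac{\gamma\big((A+B)/\sqrt2\big)}{\gamma(A)}.$$

*Proof.* For a random vector $Z$, write $\bar Z=\mathbb EZ$ and $Z_0=Z-\bar Z$. Let $a\sim\gamma(\cdot\mid A)$ be independent of $g$. Let $h=g-\Pi_Bg$, so that $\|h\|=\rho(B)$. Define
$$Y=\frac{a-h+g}{\sqrt2},\qquad \xi=\frac{a-h-g}{\sqrt2}.$$
Then $Y=(a+\Pi_Bg)/\sqrt2$ lies in $(A+B)/\sqrt2$.

For a fixed vector $v$, the law of $a-v$ has relative entropy $\log(1/\gamma(A))+\frac12|v|^2-\langle\bar a,v\rangle$. The pair $(Y,\xi)$ is an orthogonal image of $(a-h,g)$, and $h$ is a function of $g$. Hence
$$H(Y,\xi)=\log\frac1{\gamma(A)}+\frac12\|h\|^2-\langle\bar a,\bar h\rangle.$$

Apply Talagrand's inequality to the law of $\xi$ given $Y$. We obtain a standard Gaussian $\zeta$, independent of $Y$, such that $\Delta=\xi-\zeta$ satisfies
$$\|\Delta\|^2\le2\big(H(Y,\xi)-H(Y)\big)\le2\Lambda+\|h\|^2-2\langle\bar a,\bar h\rangle.$$
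Since $\bar\Delta=(\bar a-\bar h)/\sqrt2$, this rearranges to
$$\|\Delta_0\|^2+\tfrac12|\bar a+\bar h|^2\le2\Lambda+\|h\|^2.\tag{2}$$

Next, $\sqrt2a=Y+\zeta+\Delta+\sqrt2h$. Since $Y$ is independent of $\zeta$,
$$\mathbb E[\sqrt2a\mid\zeta]-\zeta=\sqrt2\,\bar a+\mathbb E[\Delta_0+\sqrt2h_0\mid\zeta].$$
By convexity, $\mathbb E[\sqrt2a\mid\zeta]\in\sqrt2A$. Therefore
$$\begin{aligned}\rho(\sqrt2A)^2&\le2|\bar a|^2+\|\Delta_0+\sqrt2h_0\|^2\\&\le4|\bar a+\bar h|^2+4|\bar h|^2+2\|\Delta_0\|^2+4\|h_0\|^2\\&\le8\big(2\Lambda+\|h\|^2\big)+4\|h\|^2,\end{aligned}$$
where the last step uses (2). ∎

**Finite priors.** Let $\mu$ have finite support $S=S_1\sqcup\dots\sqcup S_N$, and let $f_1,\dots,f_N$ be finite convex functions. For $x\in S_j$, put $B_x=\partial f_j(x)$ and $q_x=\gamma((A_x+B_x)/\sqrt2)$.

We have $A_x+B_x\subset\partial(F_\mu+f_j)(x)$. The subdifferentials of a convex function at two distinct points intersect inside a hyperplane. Hence $\sum_{x\in S_j}q_x\le1$ for each $j$. By Jensen's inequality,
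$$\sum_x\mu(x)\log\frac{q_x}{\mu(x)}\le\log\sum_xq_x\le\log N.$$
Averaging Lemma 9 over $x\sim\mu$ gives
$$\int D(\sqrt2F_\mu,x)\,d\mu\le12\sum_j\int_{S_j}D(f_j,x)\,d\mu+16\log N.\tag{3}$$

With $N=1$, this proves (a) for finitely supported $\mu$, and the second inequality in (b). The first inequality in (b) follows from Lemma 8 with $b$ constant. For (c), choose $f_j$ nearly optimal for $\Sigma_j$, take $S_j\subset\Sigma_j$, and combine (3) with Lemma 8.

**General priors in (a).** We may assume $\int D(f,x)\,d\mu<\infty$. By the law of large numbers, there are empirical measures $\mu_i\to\mu$ weakly with $\int D(f,x)\,d\mu_i\to\int D(f,x)\,d\mu$. Let $\psi_i$ be their potentials, normalized by $\psi_i(0)=0$.

The subgradients of the $\psi_i$ are uniformly bounded on bounded sets. Otherwise, along a subsequence, there are $x_i\in\partial\psi_i(v_i)$ with $v_i\to v_0$, $|x_i|\to\infty$ and $x_i/|x_i|\to u$. Monotonicity then forces $|\nabla\psi_i(v)|\to\infty$ almost everywhere on the half-space $\langle u,v-v_0\rangle>0$. This contradicts tightness of $(\mu_i)$.

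So a subsequence of $(\psi_i)$ converges locally uniformly, and its gradients converge almost everywhere. The gradient of the limit pushes $\gamma$ to $\mu$. By uniqueness, the limit is $\psi$ up to a constant. Thus $X_i=\nabla\psi_i(g)\to X=\nabla\psi(g)$ almost surely.

If $v_i\in\partial F_{\mu_i}(X_i)$ and $v_i\to v$ along a subsequence, then $X_i\in\partial\psi_i(v_i)$ gives $X\in\partial\psi(v)$. That is, $v\in\partial F_\mu(X)$. By (F3) and Fatou's lemma,
$$\mathbb ED(\sqrt2F_\mu,X)\le\liminf_i\mathbb ED(\sqrt2F_{\mu_i},X_i)\le12\int D(f,x)\,d\mu.\qquad∎$$

## 5. Uniform recovery

The following lemma does for an arbitrary cone what the polytope decomposition of Cai and Zhang [23] does for $\ell^1$.

**Lemma 10.** Let $T$ be the convex cone generated by a finite set $\mathcal G$, with $\|\Pi_Tg\|^2\le D$. Every $z\in T$ is a convex combination of vectors of length at most $\frac43|z|$, each lying in the span of at most $18D$ elements of $\mathcal G$.

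*Proof.* We may assume $T\ne\{0\}$, so $D>0$. Write $\Pi=\Pi_T$, and recall that $|\Pi w|=\max\{\langle w,z\rangle:z\in T,\ |z|\le1\}$. By comparison of support functions, it suffices to prove the following. For each $w$ with $\Pi w\ne0$, some unit vector $u$ in the span of at most $18D$ generators has $\langle w,u\rangle\ge\frac34|\Pi w|$.

Scale $w$ so that $|\Pi w|=8\sqrt D$. Put $z_*=\Pi w/|\Pi w|$ and $Z=\Pi(w+g)$. Then
$$8\sqrt D+\langle g,z_*\rangle\le|Z|\le8\sqrt D+|\Pi g|.$$

Let $\ell$ be the dimension of the face of $T$ that contains $Z$ in its relative interior. Then $Z$ lies in the span of $\ell$ generators. Almost everywhere, the derivative of $\Pi$ at $w+g$ is the orthogonal projection onto the span of this face. Gaussian integration by parts, as in [22], gives
$$\mathbb E\ell=\mathbb E\langle g,Z\rangle\le\mathbb E\,|\Pi g||Z|\le9D.$$

The variable $|\Pi g|-\langle g,z_*\rangle$ is nonnegative, with mean at most $\sqrt D$. By Markov's inequality, the events $\{\ell>18D\}$ and $\{|\Pi g|-\langle g,z_*\rangle>2\sqrt D\}$ each have probability strictly below $1/2$. Choose an outcome outside both. There $|Z|-|\Pi g|\ge6\sqrt D$. Since $\langle w+g,Z\rangle=|Z|^2$,
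$$\langle w,Z/|Z|\rangle\ge|Z|-|\Pi g|\ge6\sqrt D=\tfrac34|\Pi w|.\qquad∎$$

**Proof of Theorem 3.** As in [1, Lemma 2.1], $\tilde f\ge f$, with equality on $\Sigma$. Since $\tilde f(\hat x)\le f(x)$, the error $\hat x-x$ lies in the closed convex hull of
$$\{u-x:\ u\in\Sigma,\ f(u)\le f(x)\}.$$
Let $\mathcal G$ be a finite subset of this set, and let $T$ be the cone it generates. By (F4), $\|\Pi_Tg\|^2\le D$.

Write $z\in T$ as $\sum\lambda_iz_i$ using Lemma 10. Any two of the $z_i$ lie in a subspace spanned by at most $\lfloor36D\rfloor+1$ elements of $\Sigma$. The RIP on that subspace gives $\langle Mz_i,Mz_j\rangle\ge\langle z_i,z_j\rangle-\frac12|z_i||z_j|$. Therefore
$$|Mz|^2\ge|z|^2-\tfrac12\cdot\tfrac{16}9|z|^2=\tfrac19|z|^2.$$
This inequality passes to limits. Hence $|\hat x-x|\le3|M(\hat x-x)|\le6\eta$. ∎

**Proof of Corollary 4.** Take $f$ from Theorem 1, so that $D(f,x)\le R^2\le C(k+\log N)$ on $\Sigma$, and use $\tilde f$. On a union of $N'$ subspaces of dimension at most $k'$, a Gaussian $M$ has RIP constant $1/2$ with probability at least $1-2e^{-cm}$, provided $m\ge C(k'+\log N')$ [6].

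(a) Apply this with $k'=qk$ and $N'=N^q$, where $q=\lfloor36R^2\rfloor+1$. Then use Theorem 3.

(b) Let $\varepsilon=3e^{-m/(200k)}$. Choose $\varepsilon$-nets of the unit spheres of the $V_j$, with at most $N(3/\varepsilon)^k=Ne^{m/200}$ points in total. Apply (1) with $t=\sqrt m/4$ and take a union bound. With the stated probability, every nonnegative multiple $x'$ of a net point satisfies
$$|z|\le2|Mz|+\tfrac2{\sqrt m}\big(f(x'+z)-f(x')\big)\qquad\text{for all }z,$$
and also $|Mu|\le2|u|$ for all $u\in\Sigma$.

Given $x\in V_j$, pick such an $x'\in V_j$ with $|x-x'|\le\varepsilon|x|$. By (F3), $\partial f(x-x')$ contains a vector of length at most $R\le\sqrt m/2$. Hence
$$f(\hat x)-f(x')\le f(x)-f(x')\le f(x-x')\le\tfrac{\sqrt m}2\,\varepsilon|x|.$$
Taking $z=\hat x-x'$ gives $|\hat x-x|\le4\eta+6\varepsilon|x|$. ∎

## 6. Proof of Corollary 5

All three models are homogeneous. By Lemma 8, it suffices to bound $D(\Sigma)$.

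Let a matrix $X$ have reduced singular value decomposition $USV^T$, and let $E=UV^T$. The subdifferential of the nuclear norm at $X$ consists of the matrices $E+W$ with $U^TW=0$, $WV=0$ and $\|W\|_{\rm op}\le1$.

### Sparse and low-rank matrices

Fix $s$ rows and $s$ columns. Let $F=2\sqrt s\,\|\cdot\|_*$ on matrices supported on this block, and let $F=\infty$ elsewhere. At a matrix of rank at most $r$ on the block, $D(F,\cdot)$ has three contributions:

- the tangent component of $g$ contributes at most $2rs$;
- the term $2\sqrt s\,E$ contributes at most $4rs$;
- clipping the singular values of the normal component at $2\sqrt s$ contributes at most $s$, since its operator norm has mean at most $2\sqrt s$ and variance at most $1$.

By Lemma 8, each block model has $D\le7rs$. Theorem 2(c), applied to the $\binom ds^2$ blocks, gives
$$D(\Sigma)\le84rs+32s\log(ed/s).$$

### Tensors

We treat all tree formats together. Let $n=d^p$. Take a rooted tree of subsets of $\{1,\dots,p\}$ whose root is the full set and whose leaves are the singletons. Each internal node is partitioned by its children, of which there are at least two.

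Let $\Sigma(\mathbf r)$ be the set of tensors whose $a\times a^c$ unfolding has rank at most $r_a$ at every node $a$, with $r_{\rm root}=1$. Its number of parameters is $\nu(\mathbf r)=\sum_a\nu_a$. Here $\nu_a=dr_a$ at a leaf, and $\nu_a=r_a\prod_{b\text{ child of }a}r_b$ otherwise. Let $\mathbf r'$ be obtained by doubling $r_a$ at the internal nodes other than the root. We prove
$$D(\Sigma(\mathbf r))\le C\,\nu(\mathbf r')\,p\log d.\tag{4}$$

The star tree gives the Tucker format, with $\nu(\mathbf r')=r^p+pdr$. Tensor trains use the nodes $\{1,\dots,i\}$. Their leaf ranks are at most $\min(d,r^2)$, so $\nu(\mathbf r')\le Cpdr^2$. Thus (4) gives both tensor bounds.

List the non-root nodes as $a_1,\dots,a_q$, children before parents, so that $q\le2p$. Let $\phi$ be $\sqrt n$ times the sum of the nuclear norms of these $q$ unfoldings. The plan is to show that $\partial\phi(X)$ is good after a translation, and that few translations suffice.

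*Step 1: a good translation.* Fix $X\in\Sigma(\mathbf r)$. For a set $a$ of modes, let $U_a$ be the column space of the $a\times a^c$ unfolding of $X$. Let $P_a$ be the orthogonal projection onto $U_a\otimes(\mathbb R^d)^{\otimes a^c}$. If $b\subset a$, the range of $P_a$ lies in that of $P_b$. If $a$ and $b$ are disjoint, $P_a$ and $P_b$ commute. So the $P_{a_t}$ commute, and
$$Q_0=\prod_{i\le q}P_{a_i},\qquad Q_t=(I-P_{a_t})\prod_{i<t}P_{a_i}\quad(1\le t\le q)$$
are mutually orthogonal projections with sum $I$.

Let $E_a$ be the factor $E$ of the $a\times a^c$ unfolding. Put
$$u(X)=\sqrt n\sum_{t=1}^qE_{a_t},\qquad K=Q_0+\sum_{t=1}^qP_{a_t^c}Q_t.$$
If $|Z|\le\sqrt n$, the tensor $(I-P_{a_t^c})Q_tZ$ has length at most $\sqrt n$ and is annihilated by $P_{a_t}$ and $P_{a_t^c}$. Summing over $t$ gives
$$u(X)+Z-KZ\in\partial\phi(X).$$

The operator $P_{a_t^c}Q_t$ is a contraction of rank at most $\nu_{a_t}$. Indeed, its range lies in that of $P_{a_t^c}$, and in that of $P_b$ for every child $b$ of $a_t$. Similarly, $Q_0$ has rank at most $\nu_{\rm root}$. The vectors $Q_tg$ are independent and centered, so $\|Kg\|^2\le\nu(\mathbf r)$. Let $Z$ be the projection of $g$ onto the ball of radius $\sqrt n$. Then $|KZ|\le|Kg|$, and so
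$$\rho\big(\partial\phi(X)-u(X)\big)\le1+\sqrt{\nu(\mathbf r)}.\tag{5}$$

*Step 2: few translations.* We have $E_a=P_aE_a=P_{a^c}E_a$. Let $b$ be a non-root node. If $b\subset a$ or $b\subset a^c$, then $P_bE_a=E_a$. Otherwise $a\subsetneq b$, and $P_{b^c}E_a=E_a$. So the $b$-unfolding of $u(X)$ has rank at most $2r_b$, and at most $r_b$ if $b$ is a leaf. Thus $u(X)\in\Sigma(\mathbf r')$. Also $|u(X)|\le2pn$.

Any such tensor is a contraction of $q+1$ cores with $\nu(\mathbf r')$ entries in total. To obtain them, choose orthonormal bases of its nested column spaces and pad with zeros. The non-root cores then have operator norm at most $1$, and the root core has length at most $2pn$.

Take nets of relative precision $1/(2pn(q+1))$ in each of these norm balls, and replace the cores one at a time. This gives points $u_1,\dots,u_N$ such that every $u(X)$ is within distance $1$ of one of them, with
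$$\log N\le\nu(\mathbf r')\log\big(6pn(q+1)\big)\le C\nu(\mathbf r')\,p\log d.$$

*Step 3: the union.* Let $\Sigma_j=\{X\in\Sigma(\mathbf r):|u(X)-u_j|\le1\}$. By (5), the convex function $\phi-\langle u_j,\cdot\rangle$ shows that $D(\Sigma_j)\le(2+\sqrt{\nu(\mathbf r)})^2$. Theorem 2(c) now gives (4). ∎

## 7. Proof of Proposition 6

**(a)** The function $f$ attains its maximum over the polytope $\{\|u\|_\infty\le1,\ \|u\|_1\le k\}$ at a vertex $x$. This vertex is a $k$-sparse sign vector.

Fix an integer $\ell$. Choose $\ell k$ disjoint blocks of size $\lfloor(n-k)/(\ell k)\rfloor$ outside the support of $x$. Let $u$ have the entry $\operatorname{sign}(g_i)/\ell$ at the largest $|g_i|$ of each block, and zeros elsewhere. Then $u$ lies in the polytope, so $f(u)\le f(x)$. Moreover,
$$|u-x|^2=k(1+1/\ell),\qquad\mathbb E\langle g,u-x\rangle=(1+o(1))\,k\sqrt{2\log(n/k)}.$$
So the statistical dimension at $x$ is at least $(2-o(1))k\log(n/k)/(1+1/\ell)$. Let $\ell\to\infty$ slowly. Now use $\log N\sim k\log(n/k)$ and (F4).

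**(b)** Fix a nonzero $x\in\Sigma$. Let $B=\partial f(x)$, and let $v$ be the projection of $g$ onto $\operatorname{cone}B$. By (F4), $\|g-v\|\le R$, where $R^2=2m+36$. If $n<5R^2$, the claim follows from $D(\Sigma)\le n$. So assume $n\ge5R^2$.

We have $v\in\lambda B$, where $\lambda=\langle v,x\rangle/f(x)$. The means satisfy $\bar v\in\bar\lambda B$ and $\bar\lambda\le|\bar v|\le R$. Also $\kappa\bar\lambda\ge\mathbb E|v|\ge\sqrt{n-1}-R\ge R$. So there is an integer $0\le i<1+\log_2\kappa$ such that $t=8R\,2^{-i}$ lies in $(4\bar\lambda,8\bar\lambda]$.

With probability at least $1/2$, both $\lambda\le4\bar\lambda$ and $|g-v|\le2R$. In that case $v+(t-\lambda)\bar v/\bar\lambda$ lies in $tB$ and is within $10R$ of $g$. The variance bound in (F2) then gives $\rho(tB)\le10R+2$.

Partition $\Sigma$ according to $i$, keeping $\{0\}$ as a separate part. There are at most $3+\log_2\kappa$ parts, each with $D\le(10R+2)^2$. Apply Theorem 2(c).

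**(c)** Let $b_j=(\cos\frac{\pi j}N,\sin\frac{\pi j}N)$. For $1\le j\le N$, let $a_j=(b_j,\alpha e_j)\in\mathbb R^{2+N}$, with $\alpha>0$ small. Extend the indices by $a_{j+N}=-a_j$, and let $\Sigma=\bigcup_j\mathbb Ra_j$.

Given $f$, choose $j$ maximizing $f(a_j)$. Since $a_1,\dots,a_N$ are linearly independent, there is a linear map $M$ with $Ma_j=\cos(\pi/N)b_j$ and $Ma_i=b_i$ for $i\not\equiv j\pmod N$. The point $u=(a_{j-1}+a_{j+1})/2$ differs from $a_j$, yet $Mu=Ma_j$ and $f(u)\le f(a_j)$. So $a_j$ is not the unique minimizer.

Every $z\in\Sigma-\Sigma$ is a combination of two of $a_1,\dots,a_N$. Let $z'$ be its component in $\mathbb R^2$. Both coefficients have modulus at most $|z'|/\sin(\pi/N)$. Hence $|Mz-z'|\le\tan(\frac\pi{2N})|z'|$, and $|z|/|z'|\to1$ uniformly as $\alpha\to0$. For $N\ge3$ we have $(1+\tan\frac\pi{2N})^2-1<5/N$. This proves the claim for small $\alpha$, chosen independently of $f$. ∎

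## 8. What remains open

The results show that convexity itself is not the cause of the known sampling gaps for coherent dictionaries, simultaneous structures and low-rank tensors. They do not give polynomial-time algorithms. We also do not know whether the square in Corollary 4(a), or the factor $p\log d$ in (4), can be removed.
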